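\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\CIc}{\mathcal{C}^\infty_{\mathrm c}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

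\begin{document}

\title{Resolvent bounds for rational polygons with arbitrary trapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove high energy estimates for the Laplacian on translation surfaces and rational polygons without any assumption on trapping. Every nonempty open set controls solutions of the Helmholtz equation at frequency $\lambda$ with a loss of at most $\exp(C\lambda^{2/3}\log\lambda)$. For almost every horizontal stretching of a given translation surface, the loss is polynomial, with a universal exponent. The proof recovers the diffraction coefficients of a quasimode from the observation set, and uses their smallness to differentiate the quasimode many times. As an application, we show that the cutoff resolvent outside any rational polygonal obstacle grows subexponentially, and that it is polynomially bounded at all high frequencies for almost every aspect ratio of an obstacle with axis-parallel sides.
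\end{abstract}

\maketitle

\section{Introduction}
\label{SI}

Let $X$ be a compact connected translation surface, that is, a closed surface glued from finitely many plane polygons by translations of their sides. Away from a finite set $\Sigma$ it is flat and carries global vector fields $\pa_x,\pa_y$. Near $p\in\Sigma$ the metric is conic,
\[
  \dd r^2+r^2\,\dd\theta^2,\qquad \theta\in\R/2\pi m_p\Z,\quad m_p\in\N.
\]
The basic examples are the unfoldings of rational polygons. For $s>0$, let $X_s$ be the surface obtained from $X$ by multiplying horizontal lengths by $s$.

Write $\Delta\geq 0$ for the Friedrichs Laplacian and $\cD$ for its domain. Given a nonempty open set $\omega\subset X$, we ask how fast the best constant $K(\lambda)$ in
\begin{equation}
\label{EqI}
  \|u\|_{L^2(X)}\leq K(\lambda)\bigl(\|(\Delta-\lambda^2)u\|_{L^2(X)}+\|u\|_{L^2(\omega)}\bigr),\qquad u\in\cD,
\end{equation}
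can grow as $\lambda\to\infty$. This constant measures how well a wave can hide from $\omega$.

\begin{thm}
\label{ThmI}
Let $X$ be a compact connected translation surface.
\begin{enumerate}
\item\label{ItI1} For every nonempty open $\omega\subset X$, the estimate \eqref{EqI} holds for all large $\lambda$ with
\[
  K(\lambda)=\exp(C\lambda^{2/3}\log\lambda).
\]
\item\label{ItI2} For almost every $s>0$ and every nonempty open $\omega\subset X_s$, the estimate \eqref{EqI} holds on $X_s$ for all large $\lambda$ with
\[
  K(\lambda)=C\lambda^{38}.
\]
\end{enumerate}
\end{thm}

In particular, \emph{every} normalized eigenfunction of large frequency has $L^2$ norm at least $K(\lambda)^{-1}$ on $\omega$. The same bounds hold on rational polygons; see Corollary~\ref{CorLPoly}.

\begin{rmk}
The exponent $38$ depends neither on the surface nor on $\omega$. We have not tried to optimize it. The set of geodesics which avoid $\omega$ can be complicated. If $X$ consists of two tori glued along a slit and $\omega$ lies in one of them, then the other torus contains infinitely many trapped cylinders of closed geodesics, and a trapped minimal component when the slit has irrational direction.
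\end{rmk}

On a smooth closed manifold, \eqref{EqI} always holds with $K=e^{C\lambda}$ by Carleman estimates \cite{LR95}, and the round sphere shows that this is optimal. Much better bounds for arbitrary $\omega$ are known in special geometries: $K$ is bounded on flat tori \cite{Jaf90,BZ12} and on hyperbolic surfaces \cite{DJ18}. On polygons, Hassell--Hillairet--Marzuola \cite{HHM09} bound the mass of eigenfunctions from below when $\omega$ is a neighborhood of \emph{all} vertices; see \cite{CGM20,QD26} for polyhedra. Marklof--Rudnick \cite{MR12} treat arbitrary $\omega$ in a rational polygon, but only along a sequence of eigenfunctions of density one. Bogomolny--Schmit \cite{BS04} predict exceptional eigenfunctions which concentrate in cylinders, so one should not expect $K$ to be bounded in general. We are not aware of an earlier subexponential bound for arbitrary $\omega$ on a translation surface of higher genus.

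The high frequency theory of cone points, from Cheeger--Taylor \cite{CT82} and Melrose--Wunsch \cite{MW04} to the semiclassical estimates of Baskin--Marzuola \cite{BM22} and Hintz \cite{Hin22,Hin24}, propagates control through a cone point when \emph{all} incoming rays are controlled. Such estimates say nothing about a wave carried by trapped rays. The starting point of this paper is to use diffraction in the opposite direction. A cone point radiates in every direction, so a wave which is invisible from $\omega$ must fail to diffract, and this is a very restrictive condition.

Our main application is to scattering. By a \emph{polygonal obstacle} we mean a finite disjoint union $\cO\subset\R^2$ of closed polygons with connected complement. It is \emph{rational} if the angle between any two of its sides is a rational multiple of $\pi$. Let $R_\cO(\lambda)$ be the outgoing resolvent of the Dirichlet or Neumann Laplacian on $\R^2\setminus\cO$, and let $\cO_s=\{(s x,y)\colon(x,y)\in\cO\}$.

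\begin{thm}
\label{ThmIScat}
Let $\cO$ be a rational polygonal obstacle. For every $\chi\in\CIc(\R^2)$ and all large $\lambda$,
\[
  \|\chi R_\cO(\lambda)\chi\|_{L^2\to L^2}\leq\exp(C\lambda^{2/3}\log\lambda).
\]
If the sides of $\cO$ are parallel to the coordinate axes, then for almost every $s>0$, every $\chi$, and all large $\lambda$,
\[
  \|\chi R_{\cO_s}(\lambda)\chi\|_{L^2\to L^2}\leq C\lambda^{77}.
\]
\end{thm}

For smooth obstacles, Burq \cite{Bur98} proved the bound $e^{C\lambda}$, and exponential growth occurs for elliptic cavities \cite{BCGLL11}. Theorem~\ref{ThmIScat} shows that no cavity built from straight walls at rational angles can trap waves this well. Earlier polynomial bounds for polygons restrict either the geometry or the frequency. Baskin--Wunsch \cite{BW13} obtain the bound $C\lambda^{-1}$ outside nontrapping polygons with no three vertices collinear. Chandler-Wilde--Spence--Gibbs--Smyshlyaev \cite{CSGS20} treat special configurations with trapping between parallel walls. Lafontaine--Spence--Wunsch \cite{LSW21} allow any obstacle but exclude a set of frequencies of small measure.

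The first part of Theorem~\ref{ThmI} is deduced from the following estimate. It says that only clustering of eigenvalues can make the loss worse than polynomial.

\begin{thm}
\label{ThmICluster}
Let $\omega\subset X$ be nonempty and open. There exist $C,c_0>0$ with the following property for large $\lambda$. If $0<\eta\leq 1$, and $\Delta$ has $d$ eigenvalues in $[\lambda^2-\eta,\lambda^2+\eta]$, counted with multiplicity, then for all $u\in\cD$,
\[
  \|u\|_{L^2(X)}\leq\eta^{-2}(C\lambda)^{2 d+6}\bigl(\|(\Delta-\lambda^2)u\|_{L^2(X)}+\|u\|_{L^2(\omega)}+e^{-c_0\lambda}\|u\|_{L^2(X)}\bigr).
\]
\end{thm}

The proofs have three steps. First, a solution of the Helmholtz equation has an expansion in Bessel functions at each cone point, and the terms of fractional order are responsible for diffraction. Almost every ray leaving a cone point reaches $\omega$. Along two such rays we measure a combination of the incoming and outgoing waves which has only positive angular frequencies. Analytic continuation then bounds the fractional coefficients by the data on $\omega$.

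Second, the operator $Z=\lambda^{-1}(D_x-i D_y)$, where $D=-i\pa$, commutes with $\Delta$ away from $\Sigma$. Only the fractional terms prevent it from mapping quasimodes to quasimodes. If $u$ is a very accurate quasimode which is very small on $\omega$, then the same is therefore true of $Z u,Z^2 u,\dots,Z^d u$, after small corrections. When the spectral cluster has dimension $d$, these functions satisfy a linear relation. Factoring it produces an approximate plane wave. A plane wave has constant modulus and cannot be small on $\omega$.

Third, we bound the length of the relation. On every surface, very narrow clusters have dimension $O(\lambda^{2/3})$. For almost every stretching, a concavity argument yields a relation of degree four.

Several ingredients have precedents. Differentiating a solution and removing the resulting edge singularities is the idea behind the embedding formulae of Craster--Shanin--Doubravsky \cite{CSD03}; see Hillairet \cite{Hil10} for the spectral theory of translation surfaces. Removing one frequency at a time is familiar from Tur\'an's lemma \cite{Naz94}. The exponent $2/3$ is that of Jarn\'ik's bound for lattice points on convex curves \cite{Jar26}. Hassell \cite{Has10} used the variation of a parameter to control spectral clusters of billiards; see also \cite{LZ26}.

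\begin{rmk}
We do not prove a polynomial bound for \emph{every} rational polygon. Theorem~\ref{ThmICluster} cannot give one, since covers of the square torus have unbounded multiplicities. We also do not treat irrational polygons, on which neither the operator $Z$ nor the density of geodesics is available.
\end{rmk}

In \S\ref{SD} we define the diffraction coefficients, and in \S\ref{SO} we estimate them from $\omega$. Theorem~\ref{ThmICluster} is proved in \S\ref{SZ}, and Theorem~\ref{ThmI} in \S\ref{SC}. Polygons, obstacles and damped waves are treated in \S\ref{SL}. Appendix~\ref{SB} states the classical facts on Bessel functions and translation surfaces that we use.

\section{Diffraction coefficients}
\label{SD}

We assume that $\Sigma\neq\emptyset$; if $X$ is a torus, we mark one point, with $m_p=1$. The space $H^1(X)$ is the closure of $\CIc(X\setminus\Sigma)$ in the Dirichlet norm. The operators $D_x,D_y$ are symmetric on it. We write $\|\cdot\|$ and $\|\cdot\|_U$ for the norms of $L^2(X)$ and $L^2(U)$, and we put
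\[
  P=\Delta-\lambda^2,\qquad Z=\lambda^{-1}(D_x-i D_y),\qquad Z^*=\lambda^{-1}(D_x+i D_y).
\]
Thus $Z^*Z=\lambda^{-2}\Delta$ on $X\setminus\Sigma$. Throughout, $\lambda$ is large. Constants $C,c>0$ may depend on $X$ and $\omega$ and may change from line to line. They never depend on $\lambda$, on $u$, or on the integer $d$ below. Fix a disc $\omega'$ with closure in $\omega\setminus\Sigma$.

\begin{lemma}
\label{LemmaD}
Let $w\in\cD$ and $z\in\C$, and put $l_z(\zeta)=(\zeta-z)/\max(1,|z|)$. Then
\begin{gather}
\label{EqDIso}
  \bigl|\|Z w\|-\|w\|\bigr|\leq\|P w\|,\\
\label{EqDPlane}
  \|w\|\leq C\bigl(\lambda\|l_z(Z)w\|+\|w\|_{\omega'}+\|P w\|\bigr),
\end{gather}
with $C$ independent of $z$.
\end{lemma}

\begin{proof}
Put $\xi=\lambda(\Re z,-\Im z)$. Integration by parts gives
\[
  \lambda^2\|(Z-z)w\|^2=\|(D_x-\xi_1)w\|^2+\|(D_y-\xi_2)w\|^2
\]
for $w\in\CIc(X\setminus\Sigma)$, and hence for $w\in H^1(X)$. For $z=0$ this reads $\|Z w\|^2-\|w\|^2=\lambda^{-2}\la P w,w\ra$, which implies \eqref{EqDIso}.

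In general, the right hand side is at least $\|\nabla|w|\|^2$, by the diamagnetic inequality. The Poincar\'e inequality $\|f\|\leq C(\|\nabla f\|+\|f\|_{\omega'})$ for $f=|w|$ now gives \eqref{EqDPlane} when $|z|\leq 2$. When $|z|>2$, we have instead $\|l_z(Z)w\|\geq\|w\|-\frac12\|Z w\|\geq\frac12\|w\|-\frac12\|P w\|$.
\end{proof}

Next we replace $u\in\cD$ locally by exact solutions. Choose finitely many distinct points $p_i\in X$, including all points of $\Sigma$, and radii $r_i>0$ with the following properties. The discs $B(p_i,r_i)$ cover $X$. Each closed disc of radius $4 r_i$ about $p_i$ is an embedded Euclidean or conic disc which meets $\Sigma$ at most in its center. Let $\{\chi_i\}$ be a partition of unity with $\supp\chi_i\subset B(p_i,2 r_i)$. All $\chi_i$ are constant near each point of $\Sigma$.

The Dirichlet eigenvalues of $B(p_i,\rho)$ have the form $\mu/\rho^2$, where $O(\lambda^2)$ of the numbers $\mu$ are $O(\lambda^2)$. As $\rho$ runs through $[3 r_i,4 r_i]$, the number $\lambda^2\rho^2$ covers an interval of length $7 r_i^2\lambda^2$. For each $\lambda$ we may thus choose $\rho_i\in[3 r_i,4 r_i]$ so that $\lambda^2$ has distance at least $c$ from the spectrum of the Dirichlet Laplacian $\Delta_i$ of $B_i=B(p_i,\rho_i)$. Put
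\[
  v_i=u|_{B_i}-(\Delta_i-\lambda^2)^{-1}\bigl((P u)|_{B_i}\bigr).
\]
Then $v_i\in H^1(B_i)$ depends linearly on $u$, and
\begin{equation}
\label{EqDLocal}
  P v_i=0,\qquad \|u-v_i\|_{B_i}\leq C\|P u\|.
\end{equation}

If $p_i=p\in\Sigma$, use polar coordinates with $x+i y=r e^{i\theta}$. Separation of variables gives
\begin{equation}
\label{EqDExp}
  v_i=\sum_{\nu\in m_p^{-1}\Z}a_{p,\nu}(u)e_\nu,\qquad e_\nu=J_{|\nu|}(\lambda r)e^{i\nu\theta}.
\end{equation}
Bessel functions of the second kind are excluded since $v_i\in H^1$. The recurrence relations for Bessel functions say that
\begin{equation}
\label{EqDShift}
  Z e_\nu=-i e_{\nu-1}\quad(\nu\geq 1),\qquad Z e_\nu=i e_{\nu-1}\quad(\nu\leq 0).
\end{equation}
For $0<\nu<1$, on the other hand, $Z e_\nu$ has size $r^{\nu-1}$ and does not lie in $H^1$.

\begin{definition}
The \emph{diffraction coefficients} of $u$ are the numbers $a_{p,\nu}(u)$ with $\nu>0$ and $\nu\notin\Z$. For an integer $1\leq d\leq\lambda$, we put
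\[
  \cE_d(u)=\|P u\|+\sum_{p\in\Sigma}\ \sum_{\nu\in(0,d)\setminus\Z}|a_{p,\nu}(u)|.
\]
\end{definition}

\section{Observation of the diffraction coefficients}
\label{SO}

\begin{prop}
\label{PropO}
There exists $c_0>0$ with the following property. Let $u\in\cD$, $\|u\|=1$, and suppose that
\begin{equation}
\label{EqOEps}
  \eps:=\|P u\|+\|u\|_\omega+e^{-c_0\lambda}\leq 1.
\end{equation}
Then $\cE_d(u)\leq C^d\lambda\eps^{1/2}$ for $1\leq d\leq\lambda$.
\end{prop}

\begin{proof}
Fix $p=p_i\in\Sigma$ with $m=m_p\geq 2$. Write $r_0=r_i$ and $v=v_i=\sum a_\nu e_\nu$. We study the smoothed far field patterns
\[
  f_\pm(\theta)=\sum_\nu a_\nu\gamma_\nu e^{\pm i\pi|\nu|/2}e^{i\nu\theta},\qquad\gamma_\nu=e^{-\nu^2/(r_0\lambda)}.
\]
These series converge rapidly. Indeed, for fixed $\lambda$ the convergence of \eqref{EqDExp} implies $|a_\nu|\leq\exp(O(|\nu|\log|\nu|))$ as $|\nu|\to\infty$.

\emph{Step 1: a beam.} For $r>0$ and $\theta\in\R$, let
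\[
  g(r,\theta)=\int_\R\gamma_\nu e^{i\pi\nu/2}H_\nu^{(1)}(\lambda r)e^{i\nu\theta}\,\dd\nu.
\]
This is an exact solution of $P g=0$. Insert Sommerfeld's formula \eqref{EqBSomm} and integrate in $\nu$:
\[
  g(r,\theta)=\sqrt{r_0\lambda/\pi}\int_{\mathcal C}\exp\Bigl(i\lambda r\cos\alpha-\tfrac14 r_0\lambda(\theta+\alpha)^2\Bigr)\,\dd\alpha.
\]
On $\mathcal C$ we have $\alpha=\alpha_1+i t$ with $|\alpha_1|\leq|t|$, and $\Im\cos\alpha=\kappa(t):=\sinh t\tanh t\geq t^2/2$. For $r\geq r_0$, the real part of the exponent is therefore
\[
  -\lambda\Bigl(r\kappa(t)+\tfrac14 r_0\bigl((\theta+\alpha_1)^2-t^2\bigr)\Bigr)\leq-\lambda r_0\Bigl(\tfrac14\kappa(t)+\tfrac1{16}\theta^2\Bigr).
\]
It follows that
\begin{equation}
\label{EqOBeam}
  |g|+\lambda^{-1}|\nabla g|\leq C e^{-c\lambda\theta^2},\qquad r\geq r_0.
\end{equation}

\emph{Step 2: pairing near the cone point.} The function $e^{i\pi\nu/2}H^{(1)}_\nu$ is even in $\nu$. By Poisson summation,
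\[
  g_{\theta_0}(r,\theta):=\sum_{j\in\Z}g(r,\theta-\theta_0+2\pi m j)=\frac1m\sum_{\nu\in m^{-1}\Z}\gamma_\nu e^{i\pi|\nu|/2}H^{(1)}_{|\nu|}(\lambda r)e^{i\nu(\theta-\theta_0)}.
\]
Let $\psi_0(r)$ be a smooth function which increases from $0$ to $1$ within $(r_0,2 r_0)$. Green's formula and the Wronskian identity \eqref{EqBWr} give
\begin{equation}
\label{EqOPair}
  \int v\,[\Delta,\psi_0]g_{\theta_0}=\int_{r=2 r_0}(g_{\theta_0}\pa_r v-v\,\pa_r g_{\theta_0})\,r\,\dd\theta=-4 i f_+(\theta_0).
\end{equation}
With $\overline{g_{\theta_0}}$ in place of $g_{\theta_0}$, the result is $4 i f_-(\theta_0)$. In view of \eqref{EqDLocal} and \eqref{EqOBeam},
\begin{equation}
\label{EqOAll}
  |f_\pm(\theta_0)|\leq C\lambda\quad\text{for all }\theta_0.
\end{equation}

\emph{Step 3: propagation from $\omega$.} Call $\theta_1$ \emph{good} if the ray leaving $p$ in the direction $\theta_1$ passes through $\omega$ at some time $L>3 r_0$, before it meets $\Sigma$ again. Good directions form an open set. By (B1) in Appendix~\ref{SB}, all but countably many directions are good.

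Fix a good direction $\theta_1$. For small $\sigma>0$, the plane sector $\{0<r<L+\sigma,\ |\theta-\theta_1|<2\sigma\}$ is isometrically immersed in $X\setminus\Sigma$ with bounded multiplicity, and its part $|r-L|<\sigma$ is mapped into $\omega$. We pull $u$ back to this sector. Let $\psi_1(r)$ decrease from $1$ to $0$ within $(L-\sigma,L+\sigma)$. Let $\varphi(\theta)$ be supported in $|\theta-\theta_1|<2\sigma$ and equal to $1$ for $|\theta-\theta_1|\leq\sigma$. For $|\theta_0-\theta_1|\leq\sigma/2$, put
\[
  \Phi=\psi_0(r)\psi_1(r)\varphi(\theta)g(r,\theta-\theta_0).
\]
By \eqref{EqOBeam}, we have $\Phi=O(1)$ and
\[
  P\Phi=\varphi[\Delta,\psi_0]g+\varphi[\Delta,\psi_1]g+O(e^{-c\lambda}).
\]
The first term differs from $[\Delta,\psi_0]g_{\theta_0}$ by $O(e^{-c\lambda})$ on the conic annulus $r_0<r<2 r_0$. The second term is $O(\lambda)$ and is supported over $\omega$. Now use the identity $\int u\,P\Phi=\int(P u)\Phi$, and replace $u$ by $v$ in the first term. By \eqref{EqDLocal} and \eqref{EqOPair},
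\begin{equation}
\label{EqOGood}
  |f_\pm(\theta_0)|\leq C\lambda\bigl(\|P u\|+\|u\|_\omega+e^{-c\lambda}\bigr),
\end{equation}
where the bound for $f_-$ uses $\bar\Phi$. By compactness, \eqref{EqOGood} holds uniformly on every compact set of good directions.

\emph{Step 4: analytic continuation.} In the difference
\[
  F(\theta):=f_+(\theta)-f_-(\theta-\pi)=2 i\sum_{\nu>0}a_\nu\gamma_\nu\sin(\pi\nu)e^{-i\pi\nu/2}e^{i\nu\theta},
\]
all terms with $\nu\leq 0$ have cancelled. Hence $F$ is the boundary value of a holomorphic function of $\zeta=e^{i\theta/m}$ in the unit disc.

The set of $\theta$ for which both $\theta$ and $\theta-\pi$ are good is open and has full measure. Choose a compact subset $\Gamma$ of it which occupies at least $5/6$ of the circle. Take $c_0$ smaller than the constants $c$ in \eqref{EqOGood} for $\Gamma$ and $\Gamma-\pi$, for every $p\in\Sigma$. Then $|F|\leq C\lambda\eps$ on $\Gamma$, and $|F|\leq C\lambda$ on the whole circle by \eqref{EqOAll}.

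The normalized Poisson kernel at a point with $|\zeta|=\frac12$ is at most $3$. So $\Gamma$ has harmonic measure at least $\frac12$ there. Since $\log|F|$ is subharmonic, $|F|\leq C\lambda\eps^{1/2}$ for $|\zeta|=\frac12$. Cauchy's estimate gives
\[
  |a_\nu|\gamma_\nu|\sin\pi\nu|\leq C 2^{m\nu}\lambda\eps^{1/2},\qquad\nu>0.
\]
If $\nu\notin\Z$ and $\nu\leq\lambda$, then $|\sin\pi\nu|\geq\sin(\pi/m)$ and $\gamma_\nu\geq e^{-\nu/r_0}$. Summing over $\nu<d$ and over $p$ proves the proposition.
\end{proof}

\section{Differentiation of quasimodes}
\label{SZ}

\subsection{The derivatives}

We now construct substitutes for the functions $Z^k u$ which lie in the domain of $\Delta$.

\begin{lemma}
\label{LemmaZ}
Let $1\leq d\leq\lambda$. There exist linear maps $\cD\ni u\mapsto u_k\in\cD$, $0\leq k\leq d$, such that each of the quantities
\begin{equation}
\label{EqZErr}
  \|u_0-u\|,\qquad\|P u_k\|,\qquad\|Z u_{k-1}-u_k\|,\qquad\|Z^*u_k-u_{k-1}\|
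\end{equation}
(with $k\geq 1$ in the last two) is at most $C^d\lambda^2\cE_d(u)$. Moreover,
\begin{equation}
\label{EqZOmega}
  \|u_k\|_{\omega'}\leq C^d\lambda^2\bigl(\cE_d(u)+\|u\|_\omega\bigr).
\end{equation}
\end{lemma}

\begin{proof}
If $p_i\in\Sigma$, let $\tilde v_i$ be the series \eqref{EqDExp} with the terms $\nu\in(0,d)\setminus\Z$ removed. Otherwise let $\tilde v_i=v_i$. Since $|e_\nu|\leq 1$,
\begin{equation}
\label{EqZClose}
  P\tilde v_i=0,\qquad\|u-\tilde v_i\|_{B_i}\leq C\cE_d(u).
\end{equation}
When we apply $Z$ at most $d$ times to $\tilde v_i$, we never differentiate a term with $0<\nu<1$. By \eqref{EqDShift}, $Z^k\tilde v_i$ is thus again a series in the $e_\nu$. It converges in $H^1$ on smaller discs, because the shift of the index costs only a power of $|\nu|$ while shrinking the disc gains exponentially in $|\nu|$. Therefore
\[
  u_k:=\sum_i\chi_i Z^k\tilde v_i\in\cD,
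\]
and $\|u_0-u\|\leq C\cE_d(u)$.

Since $\sum\chi_i=1$ and $Z^*Z\tilde v_i=\tilde v_i$, we have
\begin{align*}
  P u_k&=\sum_{i,j}\chi_j[\Delta,\chi_i]Z^k(\tilde v_i-\tilde v_j),\\
  Z u_{k-1}-u_k&=\sum_{i,j}\chi_j(Z\chi_i)Z^{k-1}(\tilde v_i-\tilde v_j),\\
  Z^*u_k-u_{k-1}&=\sum_{i,j}\chi_j(Z^*\chi_i)Z^k(\tilde v_i-\tilde v_j).
\end{align*}
Each point of $\supp\nabla\chi_i\cap\supp\chi_j$ is the center of a Euclidean disc of fixed radius in $(B_i\cap B_j)\setminus\Sigma$. On this disc, $\tilde v_i-\tilde v_j$ is an exact solution of norm at most $C\cE_d(u)$. The interior estimate \eqref{EqBInt} gives the bounds on \eqref{EqZErr}. For \eqref{EqZOmega}, apply \eqref{EqBInt} to $\tilde v_i$ on discs of fixed radius in $\omega\cap B_i$, and use \eqref{EqZClose}.
\end{proof}

\subsection{Linear relations}

For a polynomial $q(\zeta)=\sum_{k\leq d}q_k\zeta^k$, write $q[u]=\sum q_k u_k$.

\begin{prop}
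\label{PropZ}
Let $\|u\|=1$, assume \eqref{EqOEps}, and let $1\leq d\leq\lambda$. If $q$ has degree at most $d$ and a coefficient of modulus at least $1$, then
\[
  1\leq(C\lambda)^d\bigl(\|q[u]\|+\lambda^3\eps^{1/2}\bigr).
\]
\end{prop}

\begin{proof}
By Proposition~\ref{PropO}, all quantities in \eqref{EqZErr} and \eqref{EqZOmega} are at most
\begin{equation}
\label{EqZE}
  E:=C^d\lambda^3\eps^{1/2}.
\end{equation}
Factor $q=b\,l_{z_1}\cdots l_{z_n}$ with $b\in\C$ and $n\leq d$, in the notation of Lemma~\ref{LemmaD}. The moduli of the coefficients of $l_{z_1}\cdots l_{z_j}$ sum to at most $2^j$. In particular, $|b|\geq 2^{-d}$.

Put $w_j=(l_{z_1}\cdots l_{z_j})[u]$, so that $w_0=u_0$ and $\|w_n\|\leq 2^d\|q[u]\|$. For $j<n$, each of
\[
  \|l_{z_{j+1}}(Z)w_j-w_{j+1}\|,\qquad\|P w_j\|,\qquad\|w_j\|_{\omega'}
\]
is at most $2^j E$. Hence \eqref{EqDPlane} gives $\|w_j\|\leq C\lambda(\|w_{j+1}\|+2^j E)$. Iterate this inequality, and use $\|w_0\|\geq 1-E$.
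\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmICluster}]
We may assume that $\|u\|=1$ and that \eqref{EqOEps} holds. If $d=0$, the claim follows from the spectral theorem. If $d>\lambda$, it is trivial because of the last term on the right. So let $1\leq d\leq\lambda$.

Let $\Pi$ be the spectral projection of $\Delta$ onto $[\lambda^2-\eta,\lambda^2+\eta]$. The $d+1$ vectors $\Pi u_0,\dots,\Pi u_d$ are linearly dependent. Thus $\Pi q[u]=0$ for some $q$ of degree at most $d$ whose largest coefficient has modulus $1$. It follows that
\[
  \|q[u]\|\leq\eta^{-1}\|P q[u]\|\leq\eta^{-1}(d+1)E.
\]
Proposition~\ref{PropZ} yields $1\leq\eta^{-1}(C\lambda)^{d+3}\eps^{1/2}$. Squaring gives the theorem.
\end{proof}

\section{Eigenvalue clusters}
\label{SC}

\subsection{Clusters on an arbitrary translation surface}

\begin{prop}
\label{PropC}
There exists $C_1$ such that, for large $\lambda$, the operator $\Delta$ has at most $C\lambda^{2/3}$ eigenvalues within distance $\exp(-C_1\lambda^{2/3})$ of $\lambda^2$.
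\end{prop}

We will use the derivatives $u_k$ to localize in direction, and then count the states in each direction after an affine change of coordinates. The count rests on the following lemma.

\begin{lemma}
\label{LemmaCCount}
Let $Y$ be a translation surface with the same area and cone angles as $X$, and let $\ell$ be the length of its shortest saddle connection. Let $\xi\in\R$ and $M\geq 1$. There exist $n\leq C_M(1+\ell^{-1})$ orthonormal functions $\phi_1,\dots,\phi_n\in L^2(Y)$ such that
\[
  \|w\|^2\leq\sum_{j=1}^n|\la w,\phi_j\ra|^2+M^{-1}\bigl(\|(D_x-\xi)w\|^2+\|D_y w\|^2\bigr),\qquad w\in H^1(Y).
\]
\end{lemma}

\begin{proof}
Let $A$ be the area. Suppose that a disc of radius $R$ is isometrically immersed in $Y\setminus\Sigma$, and that $\pi R^2/4>A$. Then two points of the concentric disc of radius $R/2$ have the same image. The segment between them closes up, and so do its translates by up to $R/2$ in both perpendicular directions. Thus $Y$ contains a cylinder of height at least $R$. Its circumference is at least $\ell$, so $R\ell\leq A$.

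By (B3), $Y$ is therefore the union of a fixed number of triangles with sides at most $C(1+\ell^{-1})$. Cut each triangle by a square grid of mesh $M^{-1/2}$. This produces at most $C_M(1+\ell^{-1})$ convex pieces, since the area of each triangle is bounded. On each piece $U$, let $\phi=|U|^{-1/2}e^{i\xi x}$, extended by zero, and apply the Poincar\'e inequality (B4) to $e^{-i\xi x}w$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropC}]
Let $d=\lceil\lambda^{2/3}\rceil$ and $\eta=\exp(-C_1\lambda^{2/3})$. Let $V$ be the spectral subspace for $[\lambda^2-\eta,\lambda^2+\eta]$. Let $V'\subset V$ be the subspace on which the diffraction coefficients with $\nu<d$ vanish. Its codimension is at most $C d$, so it suffices to show that $\dim V'\leq C d$.

For $u\in V'$ we have $\cE_d(u)\leq\eta\|u\|$. If $C_1$ is large, all quantities in \eqref{EqZErr} are thus at most $\lambda^{-5}\|u\|$. By \eqref{EqDIso}, $\|u_k\|=(1+O(\lambda^{-4}))\|u\|$ for all $k\leq d$.

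\emph{Localization in direction.} Fix a real $\varphi\in\CIc((0,1))$ with $\int\varphi^2=1$, and put $c_k=d^{-1/2}\varphi(k/d)$. For $\vartheta\in\R/2\pi\Z$, define
\[
  T_\vartheta\colon V'\to H^1(X),\qquad T_\vartheta u=\sum_k c_k e^{i k\vartheta}u_k.
\]
As an operator into $L^2(X)$, it has norm at most $C d^{1/2}$. The derivatives in the direction $\vartheta$ and in the perpendicular direction are
\[
  D_\vartheta=\tfrac\lambda2(e^{i\vartheta}Z+e^{-i\vartheta}Z^*),\qquad D_\vartheta^\perp=\tfrac{i\lambda}2(e^{i\vartheta}Z-e^{-i\vartheta}Z^*).
\]
Up to errors of norm $O(\lambda^{-3})\|u\|$, we therefore have
\begin{align*}
  (D_\vartheta-\lambda)T_\vartheta u&=\tfrac\lambda2\sum_k(c_{k-1}-2 c_k+c_{k+1})e^{i k\vartheta}u_k,\\
  D_\vartheta^\perp T_\vartheta u&=\tfrac{i\lambda}2\sum_k(c_{k-1}-c_{k+1})e^{i k\vartheta}u_k.
\end{align*}
Put $Q_\vartheta(w)=d\|(D_\vartheta-\lambda)w\|^2+d^{-1}\|D_\vartheta^\perp w\|^2$, and denote averages over $\vartheta$ by $\mathbb E$. By Parseval's identity and $\lambda^2\leq d^3$, there is a constant $C_2\geq 1$ such that
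\begin{equation}
\label{EqCAv}
  \mathbb E\|T_\vartheta u\|^2\geq\tfrac12\|u\|^2,\qquad\mathbb E\,Q_\vartheta(T_\vartheta u)\leq C_2\|u\|^2.
\end{equation}

\emph{Counting.} Let $Y_\vartheta$ be obtained from $X$ by rotating the direction $\vartheta$ to the horizontal, and then applying $(x,y)\mapsto(d^{-1/2}x,d^{1/2}y)$. This preserves area. On $Y_\vartheta$, the form $Q_\vartheta$ is the one in Lemma~\ref{LemmaCCount}, with $\xi=d^{1/2}\lambda$. Let $\ell_\vartheta$ be the length of the shortest saddle connection of $Y_\vartheta$.

Apply the lemma with $M=4 C_2$ to $w=T_\vartheta u$, and sum over an orthonormal basis of $V'$. Each $\phi_j$ contributes $\|T_\vartheta^*\phi_j\|^2\leq C d$. Averaging over $\vartheta$ and using \eqref{EqCAv}, we get
\[
  \tfrac12\dim V'\leq C d\,\mathbb E(1+\ell_\vartheta^{-1})+\tfrac14\dim V'.
\]

It remains to bound $\mathbb E\,\ell_\vartheta^{-1}$. A saddle connection of $X$ of length $L$, making an angle $\alpha$ with the direction $\vartheta$, has length at least $L\max(d^{-1/2},d^{1/2}|\sin\alpha|)$ on $Y_\vartheta$. Values of $\vartheta$ with $\ell_\vartheta\geq 1$ contribute at most $1$ to the average. Integrating in $\alpha$ over the remaining values gives
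\[
  \mathbb E\,\ell_\vartheta^{-1}\leq 1+C\sum_{L\leq d^{1/2}}\frac{\log(2+d^{1/2}/L)}{d^{1/2}L},
\]
where the sum runs over the saddle connections of $X$. By (B2), those with $2^{-j-1}d^{1/2}<L\leq 2^{-j}d^{1/2}$ contribute at most $C(j+1)2^{-j}$. The sum is thus bounded independently of $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmI}\eqref{ItI1}]
Apply Theorem~\ref{ThmICluster} with $\eta=\exp(-C_1\lambda^{2/3})$. By Proposition~\ref{PropC}, the factor $\eta^{-2}(C\lambda)^{2 d+6}$ is at most $\exp(C\lambda^{2/3}\log\lambda)$. The term with $e^{-c_0\lambda}$ can then be absorbed into the left hand side.
\end{proof}

\subsection{Clusters on almost every stretched surface}

We next show that, for almost every $s$, the horizontal kinetic energy is almost constant on each narrow cluster.

\begin{lemma}
\label{LemmaCGen}
For almost every $s>0$ there exist $C,c>0$ such that the following holds on $X_s$ for large $\lambda$. Let $V$ be the spectral subspace for $[\lambda^2-\eta,\lambda^2+\eta]$, where $\eta=c\lambda^{-12}$. Then there is $\beta\in[0,2\lambda^2]$ with
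\begin{equation}
\label{EqCGen}
  |\la D_x v,D_x\phi\ra-\beta\la v,\phi\ra|\leq C\lambda^{-5/2}\|v\|\|\phi\|,\qquad v,\phi\in V.
\end{equation}
\end{lemma}

\begin{proof}
Put $\tau=s^{-2}$. Pulled back to $X$, the Laplacian of $X_s$ has the quadratic form $\tau\|D_x v\|^2+\|D_y v\|^2$ on $H^1(X)$. Let $\mu_1(\tau)\leq\mu_2(\tau)\leq\cdots$ be its eigenvalues, with orthonormal eigenfunctions $\phi_j(\tau)$. By the Ky Fan principle, $S_n(\tau)=\mu_1(\tau)+\dots+\mu_n(\tau)$ is the minimum of the trace of this form over $n$-dimensional subspaces. So $S_n$ is a minimum of increasing affine functions, and is concave and increasing.

Fix a compact interval $I\subset(0,\infty)$. By Weyl's law, $S_n\leq C n^2$ near $I$. Hence the slope of $S_n$ lies in $[0,C n^2]$ near $I$, and for small $t>0$,
\begin{equation}
\label{EqCConc}
  \int_I\bigl(2 S_n(\tau)-S_n(\tau+t)-S_n(\tau-t)\bigr)\,\dd\tau\leq C n^2 t^2,
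\end{equation}
with a nonnegative integrand.

Call $\tau\in I$ \emph{$n$-bad} if the span of those $\phi_j(\tau)$ with $j\geq n$ and $\mu_j(\tau)\leq\mu_n(\tau)+n^{-6}$ contains unit vectors $v_\pm$ with
\[
  \|D_x v_+\|^2-\|D_x v_-\|^2\geq n^{-5/4}.
\]
For such $\tau$, bound $S_n(\tau+t)$ from above using the span of $\phi_1(\tau),\dots,\phi_{n-1}(\tau),v_-$. Bound $S_n(\tau-t)$ in the same way with $v_+$ in place of $v_-$. On adding the two bounds, the terms linear in $t$ from $\phi_1,\dots,\phi_{n-1}$ cancel, and
\[
  S_n(\tau+t)+S_n(\tau-t)\leq 2 S_n(\tau)+2 n^{-6}-t n^{-5/4}.
\]
For $t=3 n^{-19/4}$, the integrand in \eqref{EqCConc} is thus at least $n^{-6}$ at every $n$-bad point. Therefore the $n$-bad points lie in a set of measure at most $C n^8 t^2\leq C n^{-3/2}$. By the Borel--Cantelli lemma, almost every $\tau$ is $n$-bad for only finitely many $n$.

Fix such a $\tau$, and suppose $V\neq 0$. Let $n$ be the smallest index with $\mu_n(\tau)\geq\lambda^2-\eta$. Then $n$ is comparable to $\lambda^2$, and $2\eta\leq n^{-6}$ if $c$ is small. So the values of $\|D_x v\|^2$ on the unit sphere of $V$ lie in an interval of length $C\lambda^{-5/2}$. The same is true in the coordinates of $X_s$, where this form is multiplied by $\tau$. Take for $\beta$ one of these values.
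\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmI}\eqref{ItI2}]
We work on $X_s$, with $s$, $\eta$, $V$ and $\beta$ as in Lemma~\ref{LemmaCGen}. The choice of $s$ does not depend on $\omega$. Let $\|u\|=1$, and define $\eps$ by \eqref{EqOEps}. It suffices to prove that $\eps\geq c\lambda^{-38}$, so we may assume $\eps\leq\lambda^{-38}$. Then $\|P u\|<\eta$, and hence $V\neq 0$.

Apply Lemma~\ref{LemmaZ} with $d=4$, and let $E=C\lambda^3\eps^{1/2}$ be as in \eqref{EqZE}. By \eqref{EqDIso}, $\|u_2\|\leq 2$. If $\Pi$ is the projection onto $V$, the spectral theorem gives
\begin{equation}
\label{EqCProj}
  \|(1-\Pi)u_k\|+\lambda^{-1}\|\nabla(1-\Pi)u_k\|\leq C E/\eta.
\end{equation}
Since $D_x=\frac\lambda2(Z+Z^*)$, we have $D_x u_k=\frac\lambda2(u_{k-1}+u_{k+1})+O(\lambda E)$ in $L^2$ for $k=1,2,3$.

Let $\phi\in V$ be a unit vector, so that $\|D_x\phi\|\leq 2\lambda$. Using the last identity twice and integrating by parts,
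\[
  \la D_x u_2,D_x\phi\ra=\tfrac14\lambda^2\la u_0+2 u_2+u_4,\phi\ra+O(\lambda^2 E).
\]
On the other hand, \eqref{EqCGen} and \eqref{EqCProj} give
\[
  \la D_x u_2,D_x\phi\ra=\beta\la u_2,\phi\ra+O(\lambda^{-5/2})+O(\lambda^2 E/\eta).
\]
Subtract the two identities, and use \eqref{EqCProj} for the component orthogonal to $V$. For the polynomial $q(\zeta)=\zeta^4+(2-4\beta\lambda^{-2})\zeta^2+1$, we obtain
\[
  \|q[u]\|\leq C\lambda^{-9/2}+C\lambda^{15}\eps^{1/2}.
\]
Proposition~\ref{PropZ} now yields $1\leq C\lambda^{-1/2}+C\lambda^{19}\eps^{1/2}$. For large $\lambda$ this means that $\eps\geq c\lambda^{-38}$.
\end{proof}

\section{Application to polygons}
\label{SL}

\subsection{Bounded polygons}

Let $\Omega\subset\R^2$ be a bounded connected polygonal domain, possibly with holes. Assume that it is rational, in the same sense as for obstacles. Then the linear parts $\rho_e$ of the reflections in its sides $e$ generate a finite group $G$.

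The \emph{unfolding} of $\Omega$ \cite{ZK75} is the quotient $X$ of $\bar\Omega\times G$ by the identifications $(z,g)\sim(z,g\rho_e)$ for $z\in e$. With the charts $(z,g)\mapsto g z$, it is a compact connected translation surface. A function $u$ in the domain of the Dirichlet Laplacian of $\Omega$ extends to the function $(z,g)\mapsto(\det g)u(z)$, which lies in $\cD$. This extension commutes with $\Delta$. For Neumann conditions, omit the factor $\det g$.

If the sides of $\Omega$ are parallel to the axes, then $G$ consists of diagonal matrices. The unfolding of the stretched polygon $\Omega_s$ is then $X_s$. Theorem~\ref{ThmI} therefore has the following consequence.

\begin{cor}
\label{CorLPoly}
Let $\Omega$ be a rational polygon with Dirichlet or Neumann boundary conditions. For every nonempty open $\omega\subset\Omega$, the estimate \eqref{EqI} holds on $\Omega$ for large $\lambda$ with $K(\lambda)=\exp(C\lambda^{2/3}\log\lambda)$. If the sides of $\Omega$ are parallel to the axes, then for almost every $s$ and every nonempty open $\omega\subset\Omega_s$ it holds on $\Omega_s$ with $K(\lambda)=C\lambda^{38}$.
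\end{cor}

On these stretched polygons, any damping at all produces polynomial decay.

\begin{cor}
Let $\Omega$ have sides parallel to the axes. For almost every $s$, the following holds. Let $0\leq a\in L^\infty(\Omega_s)$ be bounded below by a positive constant on some nonempty open set. Then solutions of $(\pa_t^2+\Delta+a\pa_t)u=0$ on $\Omega_s$ with Dirichlet boundary conditions satisfy
\[
  \|\nabla u(t)\|+\|\pa_t u(t)\|\leq C t^{-1/78}\bigl(\|\Delta u(0)\|+\|\nabla\pa_t u(0)\|\bigr),\qquad t\geq 1.
\]
\end{cor}

\begin{proof}
If $(P+i\lambda a)v=f$, then $\lambda\|a^{1/2}v\|^2\leq\|f\|\|v\|$. Hence \eqref{EqI} gives $\|v\|\leq C K(\|f\|+\lambda^{1/2}\|f\|^{1/2}\|v\|^{1/2})$, and so $\|v\|\leq C\lambda K^2\|f\|\leq C\lambda^{77}\|f\|$.

By analyticity, $a^{1/2}$ annihilates no eigenfunction. Under this condition, decay at the rate $t^{-\alpha}$ is equivalent to $\|(P+i\lambda a)^{-1}\|\leq C\lambda^{1/\alpha-1}$ for large $\lambda$. This is the form of the Borichev--Tomilov theorem \cite{BT10} given in \cite[Proposition~2.4]{AL14}.
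\end{proof}

\subsection{Obstacles}

\begin{proof}[Proof of Theorem~\ref{ThmIScat}]
Write $B_R$ for the disc of radius $R$ about the origin. Choose $R$ so that $B_R$ contains $\cO$ and $\supp\chi$. Let $f\in L^2$ be supported in $B_R$, and put $u=R_\cO(\lambda)f$ and $U=\|u\|_{B_{2 R}\setminus\cO}$.

We first bound $u$ on the annulus $A=B_{10 R}\setminus B_{7 R}$, following Burq \cite{Bur98}. For $r\geq R$,
\[
  u=\sum_{n\in\Z}b_n H^{(1)}_{|n|}(\lambda r)e^{i n\theta}.
\]
Green's formula and \eqref{EqBWr} give $4\sum|b_n|^2=|\Im\la f,u\ra|\leq\|f\|U$. For $|n|\leq 4\lambda R$, the Hankel functions are $O(\lambda^{-1/2})$ on $A$. For $|n|>4\lambda R$, their values on $A$ are at most $C e^{-c\lambda}$ times their smallest modulus on $R\leq r\leq 2 R$. Both facts follow from \eqref{EqBDebye}. Consequently,
\begin{equation}
\label{EqLFlux}
  \|u\|_A^2\leq C\lambda^{-1}\|f\|U+C e^{-c\lambda}U^2.
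\end{equation}

Let $S\supset B_{10 R}$ be a rectangle with one side parallel to a side of $\cO$. Then $\Omega=S\setminus\cO$ is a rational polygon. Choose a nonempty open set $\omega\subset S\setminus B_{9 R}$, and a cutoff $\chi_1\in\CIc(B_{9 R})$ equal to $1$ on $B_{8 R}$. Caccioppoli's inequality gives $\|[\Delta,\chi_1]u\|\leq C\lambda\|u\|_A$. Now apply Corollary~\ref{CorLPoly} to $\chi_1 u$, which vanishes on $\omega$. Together with \eqref{EqLFlux}, we get
\[
  U\leq K\|f\|+C K\lambda^{1/2}(\|f\|U)^{1/2}+C K\lambda e^{-c\lambda}U.
\]
Since $K=e^{o(\lambda)}$, the last term can be absorbed. Thus $U\leq C\lambda K^2\|f\|$, which proves the first assertion.

For the second, apply Corollary~\ref{CorLPoly} to the polygons $[-j,j]^2\setminus\cO$ for all large integers $j$, and discard the union of the exceptional sets of $s$. For every remaining $s$ and every $R$, one of the stretched squares contains $B_{10 R}$. The argument above then applies to $\cO_s$ with $K=C\lambda^{38}$.
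\end{proof}

\appendix
\section{Review of Bessel functions and translation surfaces}
\label{SB}

For Bessel functions we refer to \cite{Wat44,Olv74}. We use the bound $|J_\nu(z)|\leq 1$ for $\nu\geq 0$ and $z>0$, and the Wronskian identity
\begin{equation}
\label{EqBWr}
  J_\nu(z)\,\pa_z H^{(1)}_\nu(z)-H^{(1)}_\nu(z)\,\pa_z J_\nu(z)=\frac{2 i}{\pi z}.
\end{equation}
Sommerfeld's formula states that for $z>0$ and $\nu\in\R$,
\begin{equation}
\label{EqBSomm}
  e^{i\pi\nu/2}H^{(1)}_\nu(z)=\frac1\pi\int_{\mathcal C}e^{i z\cos\alpha}e^{i\nu\alpha}\,\dd\alpha.
\end{equation}
Here $\mathcal C$ is the contour $\alpha=-\arctan(\sinh t)+i t$, traversed from $t=+\infty$ to $t=-\infty$. The function $z\mapsto|H_n^{(1)}(z)|$ is decreasing. Debye's asymptotic formulas imply, for $z\geq 1$,
\begin{equation}
\label{EqBDebye}
\begin{alignedat}{2}
  |H_n^{(1)}(z)|&\leq C z^{-1/2},&\qquad&0\leq n\leq\tfrac47 z,\\
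  |H_n^{(1)}(3 z)|&\leq C e^{-c n}|H_n^{(1)}(2 z)|,&&n\geq 4 z.
\end{alignedat}
\end{equation}

If $P v=0$ in a Euclidean disc $B$ of fixed radius $\rho$ with center $z_0$, then
\begin{equation}
\label{EqBInt}
  |\pa^\alpha v(z_0)|\leq(C\lambda)^{|\alpha|+1}\|v\|_B,\qquad|\alpha|\leq 2\lambda.
\end{equation}
Indeed, $v(z)e^{\lambda t}$ is harmonic in three variables. Apply the Cauchy estimates for harmonic functions on the ball of radius $\rho(|\alpha|+1)/(3\lambda)$ about $(z_0,0)$.

A \emph{saddle connection} on a translation surface is a straight segment with endpoints in $\Sigma$ and interior disjoint from $\Sigma$. We use the following facts for a compact connected translation surface with $\Sigma\neq\emptyset$; see also the survey \cite{MT02}.
\begin{enumerate}
\item[(B1)] In a direction which is parallel to no saddle connection, every infinite ray is dense \cite{ZK75}. There are only countably many saddle connections.
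\item[(B2)] The number of saddle connections of length at most $L$ is at most $C L^2$ \cite{Mas90}.
\item[(B3)] There is a triangulation with vertex set $\Sigma$ in which every triangle is inscribed in an isometrically immersed disc whose interior avoids $\Sigma$ \cite[\S4]{MS91}. The number of triangles is determined by the cone angles.
\end{enumerate}
Finally, we use the Poincar\'e inequality of Payne--Weinberger \cite{PW60}.
\begin{enumerate}
\item[(B4)] If $U\subset\R^2$ is convex with diameter $\delta$, and $w\in H^1(U)$ has mean zero, then $\|w\|_U\leq\pi^{-1}\delta\|\nabla w\|_U$.
\end{enumerate}

\end{document}
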